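\documentclass[11pt,reqno]{article}
\usepackage{fullpage,enumerate,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumptions}
\newtheorem{problem}[thm]{Open Problem}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\P{\mathbb P}\def\E{\mathbb E}\def\R{\mathbb R}\def\C{\mathbb C}
\def\D{\mathbb D}\def\Z{\mathbb Z}
\def\cF{\mathcal F}\def\cB{\mathcal B}\def\cT{\mathcal T}
\def\m{\mathfrak m}\def\M{\mathsf M}\def\ph{\varphi}\def\eps{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\title{A characterisation of the Liouville field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider random distributions in the plane that are Markov, covariant under similarities with a background charge $Q\ge0$, and locally absolutely continuous with respect to the Gaussian free field. We prove that every such field is a Liouville field: it is the free field weighted by $\exp(-\mu\int e^{\gamma h})$, where $Q=2/\gamma+\gamma/2$, and $\mu=0$ if $Q<2$. The Markov property may be arbitrarily nonlinear, and no moments are assumed. On compact Riemann surfaces the result characterises Polyakov's measure and the compactified free field.
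\end{abstract}

\section{Introduction}

\subsection{Setup and main result}

The \textbf{Liouville field} is the basic interacting conformal field theory built from the Gaussian free field (GFF). Polyakov \cite{Pol} introduced it as a model of random surfaces. It was constructed in \cite{DKRV,GRV} by weighting the GFF with $\exp(-\mu\int e^{\gamma h})$. In these constructions the exponential is an input. Its usual justification goes back to David \cite{Dav} and to Distler and Kawai \cite{DK}, who postulated an action of this shape and then tuned $\gamma$ to obtain conformal invariance. Numerical bootstrap evidence for the uniqueness of the theory is given in \cite{CKLY}.

For the GFF an axiomatic explanation exists. In analogy with Schramm's description of SLE \cite{Sch}, Berestycki, Powell and Ray \cite{BPR} showed that conformal invariance and a domain Markov property single out the GFF. Later work lowered the moment assumption \cite{BPR2}, treated all dimensions \cite{AP}, and replaced independence by a martingale condition \cite{AW}. In all these results the Markov property is \emph{linear}: the field in a subdomain is a harmonic function plus a centred fluctuation. This rules out any interaction from the start. Here we let the field depend on its boundary values in an arbitrary way, and we find all solutions which look locally like the GFF.

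We normalise the GFF so that its covariance behaves like $-\log|z-w|$. We write $\D$ for the unit disc, and $U\Subset D$ if $\bar U$ is a compact subset of $D$. Fix $Q\ge0$, the \textbf{background charge}. A \emph{similarity} is a map $f(w)=z+rw$ with $r\in\C\setminus\{0\}$. For a distribution $h$ on $f(\D)$ we set
\[
h^f=h\circ f+Q\log|r|,
\]
which is a distribution on $\D$. If $h$ looks like a GFF near $f(\bar\D)$, then $h^f$ has boundary values on the unit circle. We record them through their harmonic extension $\ph(h^f)$.

\begin{assumption}\label{ass}
Let $h$ be a random distribution on a domain $D\subset\C$.
\begin{enumerate}[(i)]
\item \textbf{(Local absolute continuity.)} For every open $D'\Subset D$, the law of $h|_{D'}$ is absolutely continuous with respect to the restriction to $D'$ of a GFF on a larger domain.
\item \textbf{(Covariant Markov property.)} There is a probability kernel $K$, from harmonic functions on $\D$ to distributions on $\D$, with the following property. For every similarity $f$ with $f(\D)\Subset D$, the conditional law of $h^f$ given the restriction of $h$ to $D\setminus f(\bar\D)$ is $K(\ph(h^f))$.
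\end{enumerate}
\end{assumption}

Nothing is required of $K$ except that it is the same for all $f$. The GFF satisfies (ii) for every $Q$, with $K(\ph)$ equal to the law $P_\ph$ of $\ph$ plus a zero boundary GFF.

If $Q\ge2$, let $\gamma\in(0,2]$ solve $Q=2/\gamma+\gamma/2$, and let $M_h$ be the \textbf{Liouville measure} ``$e^{\gamma h(z)}dz$''. For $\gamma=2$ this is the critical chaos. We use the following facts; see \cite{DS,BP} for $\gamma<2$ and \cite{DRSV1,DRSV2,Pow} for $\gamma=2$.
\begin{itemize}
\item $M_h$ is locally determined by $h$. It has no atoms, charges every open set, and gives no mass to any given circle.
\item $M_{h+g}=e^{\gamma g}M_h$ for continuous $g$, and $M_{h\circ f+Q\log|f'|}(A)=M_h(f(A))$ for conformal $f$.
\item For a GFF, the mass of a compact set has finite moments of every order in $(0,1)$.
\end{itemize}
If $Q<2$ we put $M_h=0$. A GFF restricted to a relatively compact domain $D$ and weighted by $e^{-\mu M_h(D)}$, with $\mu\ge0$, satisfies Assumptions \ref{ass}. Our main result says that no other interaction is possible.

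\begin{thm}\label{thm:main}
Suppose that $h$ satisfies Assumptions \ref{ass}. Then there is a constant $\mu\ge0$ such that the following holds for every smooth Jordan domain $U\Subset D$. Given $h$ on $D\setminus\bar U$, the law of $h|_U$ is that of the GFF in $U$ with the same boundary values, weighted by $\exp(-\mu M_h(U))$ and normalised. In particular, if $Q<2$ then this law is that of the GFF.
\end{thm}

\begin{remark}
The exponential form of the interaction, the value of $\gamma$, and covariance under all conformal maps are conclusions of the theorem. So is the threshold $Q=2$, which corresponds to central charge $1+6Q^2=25$. The normalisation of the GFF and the sign of $Q$ are immaterial, since we may replace $(h,Q)$ by $(h/\sigma,Q/\sigma)$ for any $\sigma\ne0$.
\end{remark}

The same proof characterises the Liouville measure.

\begin{corollary}\label{cor:measure}
Let $h\mapsto m_h$ be a measurable map from distributions on $\D$ to finite measures on $\D$, and let $h$ be the restriction to $\D$ of a GFF on a larger domain. Suppose that for each similarity $f$ with $f(\D)\subset\D$, almost surely $m_{h^f}(\cdot)=m_h(f(\cdot))$. Then $m_h=\mu M_h$ almost surely, for some constant $\mu\ge0$.
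\end{corollary}

Shamov's characterisation of subcritical chaos \cite{Sha} takes the rule $m_{h+g}=e^{\gamma g}m_h$ as an axiom, whereas here it is derived. For $Q\in(0,2)$, Bhatia, Gwynne and Sung \cite{BGS} proved by other means that there is no nonzero local, conformally covariant measure.

\subsection{Role of the assumptions}

Both halves of (ii) are needed. The massive GFF and the $P(\phi)_2$ fields satisfy (i) and are Markov, but their kernels change with the size of the disc. Weighting by $\exp(-M_h(D)^2)$ respects the change of coordinates but destroys the Markov property.

Assumption (i) fixes the behaviour of the field at small scales. We stress that it is an assumption: in \cite{BPR} Gaussianity is deduced from linearity, while we assume it locally and drop linearity. By \cite{BPR}, one may equivalently ask that $h$ be locally absolutely continuous with respect to a nonzero field satisfying the axioms of that paper. Some condition of this kind is necessary, since a deterministic smooth solution of $\Delta h=e^{2h/Q}$ satisfies (ii).

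We assume nothing about the densities in (i). They may vanish, and their logarithms need not be integrable. This generality is needed even to include the case $Q=2$, where $M_h$ has infinite mean. It also means that a Wiener chaos expansion of the interaction is not available.

\subsection{The case of Riemann surfaces}\label{sec:introRS}

Open Problem 6.6 of \cite{BPR} asks for the conformally invariant Markov fields on a Riemann surface, including those with an instanton component. Aru and Woessner \cite{AW} observe that their linear argument adapts to surfaces with boundary. We treat closed surfaces, under the analogue of (i).

Let $\Sigma$ be a compact connected Riemann surface with a smooth conformal metric $\hat g$, scalar curvature $R_{\hat g}$ and area form $v_{\hat g}$. For a distribution $X$ on $\Sigma$ and a holomorphic embedding $f$ of a neighbourhood of $\bar\D$, put $X^f=X\circ f+Q\log|f'|_{\hat g}$. The measures $M_{X^f}$ fit together into a measure $M_X$ on $\Sigma$. Let $\cF_f$ be generated by $X$ outside $f(\bar\D)$. A measure $\nu$ on fields is \emph{Markov in discs} if it is $\sigma$-finite on each $\cF_f$ and there is one kernel $K$ such that, for every $f$, the conditional law of $X^f$ given $\cF_f$ is $K(\ph(X^f))$.

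Let $X_0$ be the GFF on $\Sigma$ with zero average. Let $\m_\Sigma$ be the law of $c+X_0$, where $c$ has Lebesgue measure on $\R$. For $\ell>0$, the \emph{compactified GFF} $\pi_\ell$ is the law of the multivalued field $c+X_0+\int\omega$ modulo $\ell$. Here the three terms are independent, $c$ is uniform modulo $\ell$, and $\omega$ is a harmonic one-form with periods in $\ell\Z$, chosen with weight $\exp(-\frac1{4\pi}\int|\omega|^2)$. For fields modulo $\ell$ we define \emph{Markov in annuli} in the same way as for discs, with one kernel $K_A$ for each round annulus $A$. Boundary values are then taken modulo $\ell$ on each boundary circle.

\begin{thm}\label{thm:RS}
\begin{enumerate}[(a)]
\item If $\nu\ll\m_\Sigma$ is nonzero and Markov in discs, then for some $C>0$ and $\mu\ge0$,
\[
\nu(dX)=C\exp\Big(-\frac Q{4\pi}\int_\Sigma R_{\hat g}X\,dv_{\hat g}-\mu M_X(\Sigma)\Big)\m_\Sigma(dX).
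\]
\item Let $Q=0$. If a probability measure $\nu$ is equivalent to $\pi_\ell$ and is Markov in discs and annuli, then $\nu=\pi_\ell$.
\end{enumerate}
\end{thm}

The measure in (a) is the rigorous version of Polyakov's path integral from \cite{DKRV,GRV}.

\subsection{Outline}

Let $e^{-V}$ be the density of $K(\ph)$ with respect to $P_\ph$. By the Markov property, $V$ is additive over discs up to terms that depend on the field outside them. As $V$ need not be integrable, we study the bounded function $e^{iV}$. Theorem \ref{thm:mult} classifies all such multiplicative functionals, and everything else follows from it.

In Section \ref{sec:mult} we show that $e^{iV}$ is close to a constant when the boundary average $x$ is very negative, with an error exponentially small in $|x|$. The reason is that a disc contains many small discs, whose errors must be summable, as in Kakutani's theorem. A count of thick points then settles the case $Q<2$.

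In Section \ref{sec:one} we study a one-point function $R$, which measures the response of the functional to a small bump in the field. It nearly solves a linear fixed point equation, reminiscent of the smoothing transform \cite{DL}. Its average therefore nearly solves $\frac12u''-Qu'+2u=0$, whose exponents are $\gamma$ and $4/\gamma$. We deduce that, to leading order as $x\to-\infty$, $R$ is a multiple of the one-point function of the Liouville interaction.

Section \ref{sec:proof} turns this asymptotic statement into an exact integration by parts formula and concludes. Theorem \ref{thm:RS} is proved in Section \ref{sec:RS}, and Section \ref{sec:open} lists open problems.

\section{Multiplicative functionals}\label{sec:mult}

\subsection{The free field in a disc}

Let $Y$ be the centred Gaussian distribution on $\D$ with covariance $-\log|w-w'|$. It is the restriction of the whole-plane GFF with zero average on the unit circle. Let $\m$ be the law of $h=x+Y$ when $x$ has Lebesgue measure, and let $\P$ be its law when $x$ is an independent standard Gaussian. These measures are equivalent to each other, and to the law of $h^f$ for any GFF defined near $f(\bar\D)$. Until Section \ref{sec:concl}, ``a.s.'' refers to this measure class. The field $h-\ph$ is a zero boundary GFF independent of $\ph=\ph(h)$, and
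\[
\ph(w)=x+\mathrm{Re}\sum_{n\ge1}n^{-1/2}\xi_nw^n,
\]
where the $\xi_n$ are independent complex Gaussians. We write $M=M_h$, $M(g)=\int g\,dM$ and $\M=M(\D)$.

For a disc $b=B(z,r)\Subset\D$, let $h^b=h^f$ with $f(w)=z+rw$, and let $\ph^b=\ph(h^b)$. Let $\cF^b$ be generated by $h$ on $\D\setminus\bar b$. A \emph{packing of radius $\delta$} is a finite family $\cB$ of such discs, of radius $\delta$ and with disjoint closures. Let $\cF^\cB$ be generated by the field outside all of them. We use two standard facts \cite{BP,Bog}.
\begin{itemize}
\item (Markov property.) The functions $\ph$ and $\ph^b$, $b\in\cB$, are $\cF^\cB$-measurable. Given $\cF^\cB$, the fields $h^b$ are independent with laws $P_{\ph^b}$. Together with $\cF^\cB$ they determine $h$.
\item (Cameron--Martin theorem.) For $g\in C_c^\infty(\D)$, the variable $X_g=-\frac1{2\pi}(h,\Delta g)$ is independent of $\ph$. It has variance $\|g\|_\nabla^2=\frac1{2\pi}\int|\nabla g|^2$, and covariance $(g,\psi)$ with $(h,\psi)$. Adding $g$ to $h$ preserves the measure class. A function of $h$ that is a.s.\ unchanged by adding any given such $g$ is a.s.\ a function of $\ph$.
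\end{itemize}

For a function $F$ of the field, put $\av F(x)=\E F(x+Y)$, the average being over $Y$. Define
\[
[F]_{p,y}=\Big(\int_y^{y+1}\av{|F|^p}(x)\,dx\Big)^{1/p},\qquad
\|F\|_{p,\alpha}=\sup_{y\in\R}e^{-\alpha y}[F]_{p,y}.
\]
These quantities increase with $p$, and $[\cdot]_{p,y}$ satisfies H\"older's inequality. For bounded $F$ and $\alpha\ge0$, finiteness of $\|F\|_{p,\alpha}$ only concerns $y\le0$.

Let $H_tu(x)=\E u(x+B_t-Qt)$, where $B$ is a Brownian motion, and set
\[
\kappa(\alpha)=Q\alpha-\alpha^2/2 .
\]
For $t\ge1/2$ and $\alpha$ in a bounded set,
\begin{equation}\label{eq:heat}
|H_tu(x)|\le C\|u\|_{1,\alpha}\,e^{\alpha x-\kappa(\alpha)t}.
\end{equation}
Indeed, the maximum of the Gaussian kernel $p_t$ on a unit interval is at most the integral of $p_t+|p_t'|$ over that interval, and $\int(p_t+|p'_t|)(s)e^{\alpha s}ds\le Ce^{\alpha^2t/2}$.

\subsection{Zooming in}

\begin{lemma}\label{lem:scale}
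Let $b=B(z,e^{-t})\Subset\D$, and let $N_b$ be the average of $Y$ on $\partial b$. Then $h^b=x^b+Y^b$, where $x^b=x+N_b-Qt$. The variable $N_b$ is centred Gaussian with variance $t$, and $Y^b$ is a copy of $Y$ independent of $N_b$. In particular $\av{F(h^b)}=H_t\av F$.
\end{lemma}

\begin{proof}
The covariance of $N_b$ with $Y(w)$ is $-\log\max(|w-z|,e^{-t})$, which equals $t$ on $b$. Hence $Y^b=Y(z+e^{-t}\cdot)-N_b$ is uncorrelated with $N_b$ and has covariance $-\log|w-w'|$.
\end{proof}

For a function $F$ of $\ph$, set $T_bF=\E[F(\ph^b)\mid\ph]$. Suppose that $b=B(0,e^{-t})$. Given $\ph$, the coordinates of $\ph^b$ are then $x+B_t-Qt$ and $e^{-nt}\xi_n+\sqrt{1-e^{-2nt}}\,\xi'_n$, with independent $B_t$ and $\xi'_n$. Thus $T_b=H_t\otimes O_t$, where $O_t$ is an Ornstein--Uhlenbeck semigroup acting on the $\xi_n$.

A Hermite polynomial of degrees $(j_n,j'_n)$ in $(\xi_n,\bar\xi_n)$ has eigenvalue $\exp(-t\sum n(j_n+j'_n))$. It is rotation invariant only if $\sum n(j_n-j'_n)=0$. Therefore
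\begin{equation}\label{eq:gap}
\|O_tF\|_{L^2}\le e^{-2t}\|F\|_{L^2}\qquad\text{if $F$ is centred and rotation invariant.}
\end{equation}

\begin{lemma}\label{lem:zoom}
Let $b=B(z,e^{-t})$ with $|z|\le1/4$ and $t\ge2$, and let $\alpha$ range over a bounded set. Then
\[
\|T_bF\|_{4,\alpha}\le Ce^{-\kappa(\alpha)t}\|F\|_{4/3,\alpha}.
\]
If $F$ is rotation invariant and $\av F=0$, then also $\|T_bF\|_{4,\alpha}\le Ce^{-(\kappa(\alpha)+2)t}\|F\|_{2,\alpha}$.
\end{lemma}

\begin{proof}
With $b'=B(z,1/2)$ and $s=t-\log2$, we have $T_b=T_{b'}(H_s\otimes O_s)$. The operator $T_{b'}$ is bounded for $\|\cdot\|_{4,\alpha}$, by Jensen's inequality, Lemma \ref{lem:scale} and \eqref{eq:heat}. By Nelson's hypercontractivity \cite{Nel}, $O_s$ is a contraction from $L^{4/3}$ to $L^4$ for $s\ge\log3$, and $O_1$ is a contraction from $L^2$ to $L^4$. Minkowski's inequality and \eqref{eq:heat} give the first bound. For the second, write $O_s=O_1O_{s-1}$ and use \eqref{eq:gap} as well.
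\end{proof}

\subsection{Definition and a priori estimates}

\begin{defn}
A \textbf{multiplicative functional} is a measurable, rotation invariant function $\Theta$ of $h$, with $|\Theta|\in\{0,1\}$ and not a.s.\ zero, such that for every disc $b\Subset\D$,
\[
\Theta(h)=\Theta(h^b)\,\Theta^b\quad\text{a.s., for some $\cF^b$-measurable $\Theta^b$.}
\]
\end{defn}

\begin{thm}\label{thm:mult}
Every multiplicative functional has the form $\Theta=c(\ph)e^{i\mu\M}$ for some $\mu\in\R$.
\end{thm}

Fix a multiplicative functional $\Theta$. From now on constants may depend on $Q$ and $\Theta$. We take $\Theta^b=0$ when $\Theta(h^b)$ vanishes a.s.\ given $\cF^b$. This determines $\Theta^b$, and $|\Theta^b|\in\{0,1\}$. Multiplying $\Theta$ by a rotation invariant phase that depends only on $\ph$ preserves the definition, so we may assume that $\E[\Theta\mid\ph]\ge0$. Set
\[
a(\ph)=1-\E[\Theta\mid\ph]\in[0,1],\qquad\text{so that}\qquad \E[\,|\Theta-1|^2\mid\ph]\le2a(\ph).
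\]

Let $\cB$ be a packing, and condition on $\cF^\cB$. Then $\Theta$ is an element of $\bigotimes_bL^2(P_{\ph^b})$. For each $b$ it is fixed by the projection onto the span of $\Theta(h^b)$ in the $b$th factor. These projections commute, so there is an $\cF^\cB$-measurable $\Theta^\cB$ with $|\Theta^\cB|\le1$ and
\begin{equation}\label{eq:product}
\Theta=\Theta^\cB\prod_{b\in\cB}\Theta(h^b),\qquad \Theta^b=\Theta^\cB\prod_{b'\ne b}\Theta(h^{b'}).
\end{equation}
Consequently
\begin{equation}\label{eq:super}
|\E[\Theta\mid\cF^\cB]|\le\prod_{b\in\cB}(1-a(\ph^b)),\qquad\text{and hence}\qquad a(\ph)\ge\E\big[\max_{b\in\cB}a(\ph^b)\mid\ph\big].
\end{equation}

\begin{lemma}\label{lem:small}
For every $\eta>0$, we have $\P\big(\Theta\ne0,\ \sum_{b\in\cB}a(\ph^b)>\eta\big)\to0$ as $\delta\to0$, uniformly over packings of radius $\delta$.
\end{lemma}

\begin{proof}
For $\psi\in C_c^\infty(\D)$, the conditional variance of $(h,\psi)$ given $\cF^\cB$ is at most $C|\cB|\delta^4\le C\delta^2$. So $\E[F\mid\cF^\cB]\to F$ in $L^2(\P)$, uniformly in $\cB$, when $F=e^{i(h,\psi)}$. By density the same holds for $F=\Theta$. On the event in the statement, $|\Theta|=1$, while $|\E[\Theta\mid\cF^\cB]|\le e^{-\eta}$ by \eqref{eq:super}.
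\end{proof}

\begin{prop}\label{prop:decay}
If $t$ is large and $|y+2Qt|\le\sqrt t$, then $\int_y^{y+1}\av a\le Ce^{-t}$.
\end{prop}

\begin{proof}
Let $p=\P(\Theta\ne0)>0$, and take a packing of radius $e^{-t}$ with $n\ge ce^{2t}$ discs. By Lemma \ref{lem:small}, $\sum_ba(\ph^b)\le1$ with probability at least $p/2$. On that event at least half of the discs have $a(\ph^b)\le2/n$. So some disc $b$ satisfies $\P(a(\ph^b)\le2/n)\ge p/4$. By Lemma \ref{lem:scale}, for $L$ large and independent of $t$, the set
\[
E=\{\ph:\ a(\ph)\le2/n,\ |x+Qt|\le L\sqrt t\}
\]
satisfies $\P(\ph^b\in E)\ge p/8$.

By \eqref{eq:super} for the single disc $B(0,e^{-t})$, we have $(H_t\otimes O_t)a\le a\le2/n$ on $E$. If $|x+Qt|\le L\sqrt t$ and $x'\in[y,y+1]$, the kernel of $H_t$ from $x$ to $x'$ is at least $ct^{-1/2}$. By \eqref{eq:gap}, $O_ta(x',\cdot)$ is within $e^{-2t}$ of the constant $\av a(x')$ in $L^2$. The coefficients $\xi^b$ of $\ph^b$ have the same law as $\xi$, so
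\[
\frac2n\ \ge\ \frac c{\sqrt t}\int_y^{y+1}\E\big[\mathbf 1_E(\ph^b)\,O_ta(x',\xi^b)\big]dx'
\ \ge\ \frac c{\sqrt t}\Big(\frac p8\int_y^{y+1}\av a-e^{-2t}\Big).\qedhere
\]
\end{proof}

For $Q>0$ we may take $t=|y|/(2Q)$, which gives
\begin{equation}\label{eq:beta}
\|a\|_{1,\beta}<\infty,\qquad\text{where }\beta=\frac1{2Q}.
\end{equation}

\subsection{The case $Q<2$}

\begin{proof}[Proof of Theorem \ref{thm:mult} for $Q<2$]
It suffices to show that $a=0$ a.s. If $Q=0$, let $t\to\infty$ in Proposition \ref{prop:decay}. Let $0<Q<2$, and suppose that $a$ is not a.s.\ zero.

By \eqref{eq:super}, $H_t\av a\le\av a$ almost everywhere. So $u=H_1\av a$ is bounded, continuous and strictly positive, with $H_tu\le u\le\av a$. Thus $u(x+B_t-Qt)$ is a supermartingale. Stopping it when $x+B_t-Qt$ hits $0$ shows that $\av a(x)\ge u(0)>0$ for almost every $x\ge0$.

Fix $\alpha\in(Q,2)$. For integer $t$, choose a packing $\cB$ of radius $\delta=e^{-t}$ with at least $c\delta^{-2}$ discs, and set
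\[
w_b=\delta^2e^{\alpha N_b-\alpha^2t/2},\qquad W=\sum_{b\in\cB}w_b .
\]
Let $M^\alpha$ be the subcritical chaos of $Y$ with parameter $\alpha$, whose total mass is integrable. If $\ph_b$ denotes the harmonic extension of $Y$ in $b$ and $\mathrm{CR}$ the conformal radius, then
\[
\E[M^\alpha(b)\mid\cF^\cB]=\int_be^{\alpha\ph_b(w)}\mathrm{CR}(w,b)^{\alpha^2/2}dw\ge c\,w_b,
\]
by Jensen's inequality on circles. Hence $W\le C\,\E[M^\alpha(\D)\mid\cF^\cB]$, and the variables $W$ are uniformly integrable.

Now fix $x$ and average over $Y$ only. By Lemma \ref{lem:scale},
\[
\E\sum_bw_b\,a(\ph^b)=\delta^2|\cB|\ \E\av a\big(x+B_t+(\alpha-Q)t\big)\ge c_0
\]
for all large $t$, where $c_0>0$ does not depend on $x$. Choose $L$ such that $\E[W;W>L]\le c_0/2$ for all $t$. Since $\sum_bw_ba(\ph^b)\le L\max_ba(\ph^b)+W\mathbf 1_{W>L}$, the second part of \eqref{eq:super} gives $\av a(x)\ge c_0/(2L)$ for almost every $x\in\R$. This contradicts \eqref{eq:beta}.
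\end{proof}

\section{Identifying the one-point function}\label{sec:one}

Let now $Q\ge2$. We damp $\Theta$ by the Liouville interaction, and set
\[
\Psi=\Theta e^{-\M},\qquad \Psi^b=\Theta^be^{-M(\D\setminus\bar b)},\qquad\text{so that}\qquad\Psi=\Psi(h^b)\Psi^b .
\]
We have $\M(x+Y)=e^{\gamma x}\M(Y)$ and $\beta/\gamma\le1/4$, so $\av{\min(1,\M)}(x)\le Ce^{\beta x}$. Together with \eqref{eq:beta} this gives
\begin{equation}\label{eq:Psi}
\big\||\Psi-1|^2\big\|_{1,\beta}<\infty .
\end{equation}

We fix the following constants, which depend only on $Q$:
\[
\theta_1=\beta/9,\qquad\eps=\theta_1/8,\qquad\theta_2=\eps/4,\qquad\eps'=\theta_2/8,
\]
and an integer $k\ge(Q+1)/\theta_2$. Let $\chi\in C_c^\infty(B(0,1/4))$ be real and radial, with $\int\chi=1$ and with vanishing moments of orders $1,\dots,k$. Put $\chi_\delta=\delta^{-2}\chi(\cdot/\delta)$. The \textbf{one-point function} of $\Theta$ is
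\[
R(\ph)=\E[\Psi X_\chi\mid\ph]=\E[(\Psi-1)X_\chi\mid\ph].
\]
It is bounded and rotation invariant. By Cauchy--Schwarz and \eqref{eq:Psi}, $\|R\|_{2,\beta/2}<\infty$. The aim of this section is the following result.

\begin{prop}\label{prop:one}
To each multiplicative functional one can attach a number $\Lambda(\Theta)\in\C$ with the following property. Let $S=\sum_js_jR_j$ be a finite linear combination of one-point functions with $\sum_js_j\Lambda(\Theta_j)=0$. If $\gamma<2$, then $\|S\|_{2,\alpha}<\infty$ for some $\alpha\in(\gamma,Q]$. If $\gamma=2$, then $\|S\|_{2,2}<\infty$.
\end{prop}

The function $\kappa$ increases on $[0,Q]$, and $\kappa(\gamma)=2$. Also $\kappa\ge1/8$ on $[\beta/2,Q]$, and $\gamma\ge2/Q=4\beta$.

\subsection{An approximate fixed point equation}

For $b=b_z=B(z,\delta)$, put $\chi^b=\chi((\cdot-z)/\delta)$. Scale invariance of the Dirichlet energy gives $X_{\chi^b}(h)=X_\chi(h^b)$. Therefore
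\begin{equation}\label{eq:conv}
X_{g*\chi_\delta}=\delta^{-2}\int g(z)X_\chi(h^{b_z})\,dz,\qquad
\E[\Psi X_\chi(h^b)\mid\cF^b]=\Psi^bR(\ph^b).
\end{equation}
With $\delta=e^{-t}$, define $\cT_tF=e^{2t}\int\chi(z)T_{b_z}F\,dz$.

\begin{lemma}\label{lem:fix}
Let $\alpha\in[\beta/2,Q]$. Let $S$ be a linear combination of one-point functions, each of which has finite $\|\cdot\|_{2,\alpha}$ norm. Then for $t\ge2$ and $y\in\R$,
\[
\big[S-\cT_t\av S\big]_{2,y}\le C\,\omega(t,y),\qquad\text{where}\quad
\omega(t,y)=e^{-kt}+e^{2t+(\alpha+\beta/3)y}+e^{-t/8+\alpha y}.
\]
\end{lemma}

\begin{proof}
By linearity we may take $S=R$. The moment conditions give $\|\chi-\chi*\chi_\delta\|_\nabla\le C\delta^k$. So \eqref{eq:conv} with $g=\chi$ yields
\[
R=\cT_tR+e^{2t}\int\chi(z)\,\E\big[(\Psi^{b_z}-1)R(\ph^{b_z})\mid\ph\big]\,dz+O(e^{-kt}).
\]
By H\"older's inequality, the conditional expectation is bounded in modulus by $F_1F_2$, where
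\[
F_1=\E\big[|\Psi^b-1|^3\mid\ph\big]^{1/3},\qquad F_2=\big(T_b|R|^{3/2}\big)^{2/3}.
\]
Since $|\Psi^b|\le1$, we have $|\Psi^b-1|\le|\Psi-1|+|\Psi(h^b)-1|$. Thus $\|F_1\|_{3,\beta/3}\le C$, by \eqref{eq:Psi}, Lemma \ref{lem:scale} and \eqref{eq:heat}. The first part of Lemma \ref{lem:zoom}, applied to $|R|^{3/2}$ with exponent $3\alpha/2$, gives $\|F_2\|_{6,\alpha}\le C\|R\|_{2,\alpha}$. Here we used that $\kappa(\beta)$ and $\kappa(3\alpha/2)$ are nonnegative. Hence $\|F_1F_2\|_{2,\alpha+\beta/3}\le C$, which accounts for the second term of $\omega$.

Finally, the second part of Lemma \ref{lem:zoom} gives $\|\cT_t(R-\av R)\|_{2,\alpha}\le Ce^{-\kappa(\alpha)t}\le Ce^{-t/8}$.
\end{proof}

We use this lemma with $t$ depending on $y$. For $\theta\in\{\theta_1,\theta_2\}$, our choice of constants gives
\begin{equation}\label{eq:omega}
\omega(2+\theta|y|,y)\le Ce^{(\alpha+\theta/8)y},\qquad y\le0 .
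\end{equation}

\subsection{Asymptotics}

\begin{lemma}\label{lem:ode}
In the setting of Lemma \ref{lem:fix}, let $u=\av S$ and $0<\alpha_1\le\alpha+\eps$. Then there are constants $\Lambda,\Lambda'$ such that $[u-u_0]_{2,y}\le Ce^{\alpha_1y}$ for $y\le0$, where
\[
u_0(x)=\begin{cases}0&\text{if }\alpha_1<\gamma,\\
\Lambda e^{\gamma x}&\text{if }\gamma<\alpha_1<4/\gamma,\\
(\Lambda x+\Lambda')e^{2x}&\text{if }\gamma=2<\alpha_1.\end{cases}
\]
\end{lemma}

\begin{proof}
Let $G_t=e^{2t}H_t$. This is the semigroup generated by
\[
\mathcal L=\tfrac12\partial^2-Q\partial+2=\tfrac12(\partial-\gamma)(\partial-4/\gamma).
\]
By Lemma \ref{lem:scale}, $\av{\cT_tu}=G_tu$. Averaging the estimate of Lemma \ref{lem:fix} therefore gives $[u-G_tu]_{2,y}\le C\omega(t,y)$ for all $t\ge2$ and all $y$. For $s\in[1,2]$, write
\[
u-G_su=(u-G_{t+s}u)-G_s(u-G_tu).
\]
Split $u-G_tu$ into three pieces according to the three terms of $\omega$, and apply \eqref{eq:heat} to each. This gives $[u-G_su]_{2,y}\le C\omega(t,y)$ for every $t\ge2$. By \eqref{eq:omega} with $\theta=\theta_1$,
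\[
[u-G_su]_{2,y}\le Ce^{(\alpha+\eps)y},\qquad y\le0,\ s\in[1,2].
\]

Take $\varrho\in C_c^\infty(1,2)$ with integral one, and let $v=\int\varrho(s)G_su\,ds$. This function is smooth, and
\[
u-v=\int\varrho(s)(u-G_su)\,ds,\qquad \mathcal Lv=\int\varrho'(s)(u-G_su)\,ds.
\]
So both $[u-v]_{2,y}$ and $[\mathcal Lv]_{2,y}$ are $O(e^{\alpha_1y})$ as $y\to-\infty$.

It remains to solve the differential equation. Suppose that $[(\partial-\zeta)w]_{1,y}=O(e^{\alpha_1y})$. If $\alpha_1<\zeta$, integrating from $0$ gives $w(y)=O(e^{\alpha_1y})$. If $\alpha_1>\zeta$, integrating from $-\infty$ gives $w(y)=ce^{\zeta y}+O(e^{\alpha_1y})$. Apply this to $w=(\partial-\gamma)v$ with $\zeta=4/\gamma$, and then to $v$ with $\zeta=\gamma$. In the third case, the term $ce^{2y}$ in $w$ integrates to $cye^{2y}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:one}]
We first transfer bounds from $\av S$ back to $S$. In the setting of Lemma \ref{lem:fix}, suppose that $\|\av S\|_{2,\alpha_1}<\infty$ for some $\alpha_1\in[\alpha,Q]$. By Lemma \ref{lem:zoom}, $[\cT_t\av S]_{2,y}\le Ce^{(2-\kappa(\alpha_1))t+\alpha_1y}$. Taking $t=2+\theta_2|y|$ and using \eqref{eq:omega}, we obtain
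\begin{equation}\label{eq:transfer}
\|S\|_{2,\alpha_2}<\infty,\qquad\text{where}\quad\alpha_2=\min\big\{\alpha+\eps',\ \alpha_1-\theta_2(2-\kappa(\alpha_1))\big\}.
\end{equation}

Suppose that $\|R\|_{2,\alpha}<\infty$ for some $\alpha\in[\beta/2,\gamma)$. If $\alpha+\eps<\gamma$, apply Lemma \ref{lem:ode} and \eqref{eq:transfer} with $\alpha_1=\alpha+\eps$. Since $\eps-2\theta_2\ge\eps'$, this improves $\alpha$ to $\alpha+\eps'$. Otherwise let $\alpha_1\uparrow\gamma$. Since $\kappa(\gamma)=2$, this improves $\alpha$ to any number below $\min(\alpha+\eps',\gamma)$. Starting from $\alpha=\beta/2$, we conclude that $\|R\|_{2,\alpha}<\infty$ for every $\alpha\in(0,\gamma)$.

Now take $\alpha=\gamma-\eps'/2$. Apply Lemma \ref{lem:ode} to $R$, with $\alpha_1=\min(\alpha+\eps,Q)$ if $\gamma<2$ and with $\alpha_1=\alpha+\eps$ if $\gamma=2$. Let $\Lambda(\Theta)$ be the resulting constant $\Lambda$.

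Let $S$ be as in the statement, so that the leading terms cancel in $\av S$. If $\gamma<2$, then $\|\av S\|_{2,\alpha_1}<\infty$ and $\kappa(\alpha_1)>2$, so \eqref{eq:transfer} gives an exponent $\alpha_2>\gamma$. If $\gamma=2$, then $\|\av S\|_{2,2}<\infty$, and \eqref{eq:transfer} with $\alpha_1=2$ gives $\alpha_2=2$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Integration by parts}

We continue with $Q\ge2$, and take expectations under $\P$. The next identity says that the derivative of $\Psi$ in the direction $g$ is $\lambda M(g)\Psi$, in the weak sense. Note that $M(g)\Psi$ is bounded.

\begin{prop}\label{prop:ibp}
There is $\lambda\in\C$ such that for all real $g,\psi\in C_c^\infty(\D)$, with $\Phi=e^{i(h,\psi)}$,
\begin{equation}\label{eq:ibp}
\E\big[\Psi\Phi\,(X_g-i(g,\psi))\big]=\lambda\,\E\big[\Psi\Phi\,M(g)\big].
\end{equation}
\end{prop}

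\begin{proof}
Let $R_0$ be the one-point function of the constant functional $1$. Differentiating $\E[\exp(-\int e^{s\gamma\chi}dM)\mid\ph]$ at $s=0$ with the Cameron--Martin theorem gives
\begin{equation}\label{eq:R0}
R_0(\ph)=-\gamma\,\E[e^{-\M}M(\chi)\mid\ph].
\end{equation}
Choose $(s,s_0)\ne(0,0)$ with $s\Lambda(\Theta)+s_0\Lambda(1)=0$, and put $S=sR+s_0R_0$.

Let $b=b_z=B(z,\delta)$, with $z$ in the support of $g$ and $\delta=e^{-t}$ small. Write $\Phi=\Phi^be^{i\zeta_b}$, where $\zeta_b$ is the zero boundary part of $h$ in $b$ tested against $\psi$. Then $\Phi^b$ is $\cF^b$-measurable, and $\zeta_b$ is a centred Gaussian of variance $O(\delta^4)$, independent of $\cF^b$. For a function $F$ of $\ph$, define
\[
I_\delta(F)=\delta^{-2}\int g(z)\,\E\big[\Psi^b\Phi^bF(\ph^b)\big]\,dz .
\]
We will show that, as $\delta\to0$,
\[
I_\delta(R)\to\E\big[\Psi\Phi(X_g-i(g,\psi))\big],\qquad I_\delta(R_0)\to-\gamma\,\E[\Psi\Phi M(g)],\qquad I_\delta(S)\to0 .
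\]
This suffices. If $s=0$, it would give $\Psi M(g)=0$ a.s.\ for all $g$, which is false. So $s\ne0$, and \eqref{eq:ibp} holds with $\lambda=\gamma s_0/s$.

\medskip\noindent\emph{Step 1: the limit of $I_\delta(R)$.}
Let $Z_b=X_\chi(h^b)-i(\chi^b,\psi)$. Gaussian integration by parts gives $\E[e^{i\zeta_b}Z_b\mid\cF^b]=0$. Since $(\chi^b,\psi)=O(\delta^2)$, it follows that
\begin{align*}
\E[\Psi(h^b)e^{i\zeta_b}Z_b\mid\cF^b]&=\E[(\Psi(h^b)-1)e^{i\zeta_b}Z_b\mid\cF^b]\\
&=R(\ph^b)+O(\delta^2)\,\E\big[|\Psi(h^b)-1|^2\mid\cF^b\big]^{1/2}.
\end{align*}
Also $\E|\Psi(h^b)-1|^2\le Ce^{-\kappa(\beta)t}\to0$, by \eqref{eq:Psi}, Lemma \ref{lem:scale} and \eqref{eq:heat}. Multiply by $\delta^{-2}g(z)\Psi^b\Phi^b$, take expectations, and integrate over $z$. By \eqref{eq:conv}, the left side of \eqref{eq:ibp} with $g*\chi_\delta$ in place of $g$ equals $I_\delta(R)+o(1)$. Finally $g*\chi_\delta\to g$ in $C_c^\infty(\D)$.

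\medskip\noindent\emph{Step 2: the limit of $I_\delta(R_0)$.}
By \eqref{eq:R0} and the covariance of $M$,
\[
I_\delta(R_0)=-\gamma\delta^{-2}\int g(z)\,\E\big[\Theta^b\Phi^be^{-\M}M(\chi^b)\big]\,dz .
\]
If we replace $\Theta^b\Phi^b$ by $\Theta\Phi$, we get $-\gamma\E[\Psi\Phi M(g*\chi_\delta)]$, which has the required limit. To bound the error, write the integral over $z$ as an average of sums over translates of $3\delta\Z^2$. It is then enough to show that, uniformly over packings of radius $\delta$,
\[
e^{-\M}\sum_{b\in\cB}M(b)\Delta_b\to0\quad\text{in probability,}\qquad\text{where }\Delta_b=|\Theta^b|\,\big|1-\Theta(h^b)e^{i\zeta_b}\big|,
\]
because this variable is bounded by $2$.

On $\{\Theta=0\}$, \eqref{eq:product} shows that $\Theta^b\ne0$ for at most one $b\in\cB$. The variable is then at most $\max_bM(b)$, which tends to $0$ because $M$ has no atoms. On $\{\Theta\ne0\}$ it is at most $\max_b\Delta_b$. We have
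\[
\E\Big[\sum_b\Delta_b^2\ \Big|\ \cF^\cB\Big]\le4\sum_ba(\ph^b)+C\delta^2,
\]
so Lemma \ref{lem:small} and the conditional Markov inequality finish this step.

\medskip\noindent\emph{Step 3: the limit of $I_\delta(S)$.}
If $\gamma<2$, then Proposition \ref{prop:one}, Lemma \ref{lem:scale} and \eqref{eq:heat} give $\delta^{-2}\E|S(\ph^b)|\le Ce^{(2-\kappa(\alpha))t}$. This tends to $0$ because $\alpha\in(\gamma,Q]$.

If $\gamma=Q=2$, we use the damping. By Cauchy--Schwarz,
\[
\Big(\delta^{-2}\E|\Psi^bS(\ph^b)|\Big)^2\le\delta^{-2}\E\big[e^{-2x^b}|S(\ph^b)|^2\big]\cdot\delta^{-2}\E\big[e^{2x^b}e^{-2M(\D\setminus\bar b)}\big].
\]
The first factor is bounded, since $\|e^{-2x}|S|^2\|_{1,2}<\infty$ and $\kappa(2)=2$. In the second factor, $\delta^{-2}e^{2x^b}=e^{2x}e^{2N_b-2t}$. Weighting by $e^{2N_b-2t}$ shifts $Y$ by $-2\log\max(|\cdot-z|,\delta)$, so this factor equals
\[
\E\Big[e^{2x}\exp\Big(-2\int_{\D\setminus\bar b}|w-z|^{-4}M(dw)\Big)\Big].
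\]
By dominated convergence, it suffices to show that $J=\int_\D|w-z|^{-4}M(dw)$ is a.s.\ infinite for each $z$. This is the boundary case of the Seiberg bound. For every small $\delta$,
\[
J\ge\delta^{-4}M(b)=e^{2x+2N_b}\,\M(Y^b).
\]
Here $\M(Y^b)>0$ has a fixed law, and $N_b$ is centred Gaussian with variance $t\to\infty$. Hence $\P(J=\infty)\ge1/2$. This event belongs to the germ $\sigma$-algebra of the GFF at $z$, which is trivial, so it has probability one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mult} for $Q\ge2$]
Take $g$ with $\|g\|_\nabla=1$, and write $h=h^\perp+X_g\,g$. The two terms are independent, and $X_g$ has the standard Gaussian density $n$. For $\tau\in\R$, apply \eqref{eq:ibp} with $\psi$ replaced by $\psi-\frac1{2\pi}(\tau-(g,\psi))\Delta g$. Then $\Phi=e^{i\tau X_g}e^{i(h^\perp,\psi)}$. As $\psi$ is arbitrary, we may condition on $h^\perp$. Writing $F(s)=\Psi(h^\perp+sg)$, we find that a.s., for all $\tau$,
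\[
\int F(s)(s-i\tau)e^{i\tau s}n(s)\,ds=\lambda\int F(s)M_{h^\perp+sg}(g)\,e^{i\tau s}n(s)\,ds.
\]
By uniqueness of Fourier transforms, $F'=\lambda M_{h^\perp+sg}(g)F$ in the sense of distributions. Also $\frac d{ds}\M(h^\perp+sg)=\gamma M_{h^\perp+sg}(g)$. So $\Psi e^{-\lambda\M/\gamma}$ does not depend on $s$.

This holds for every $g$, so $\Theta e^{-(1+\lambda/\gamma)\M}$ is a function of $\ph$. When this function is nonzero, $|\Theta|=1$ a.s.\ given $\ph$. But the conditional law of $\M$ given $\ph$ has no atoms, since $\M(h+sg)$ is strictly increasing in $s$ for nonzero $g\ge0$. Therefore $1+\lambda/\gamma$ is purely imaginary.
\end{proof}

\begin{lemma}\label{lem:add}
Let $V$ be a real function of $h$, and let $E$ be an event that depends only on $\ph$. Suppose that $\mathbf 1_Ee^{isV}$ is a multiplicative functional for $s=1$ and $s=\sqrt2$. Then $V=\mu\M+c(\ph)$ on $E$, for some $\mu\in\R$.
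\end{lemma}

\begin{proof}
Take two conditionally independent copies of $h$ given $\ph\in E$. Let $V_*$ and $\M_*$ be the differences between the two values of $V$ and of $\M$. By Theorem \ref{thm:mult}, there are $\mu,\mu'$ such that $V_*-\mu\M_*$ and $\sqrt2(V_*-\mu'\M_*)$ lie in $2\pi\Z$. So $(\mu-\mu')\M_*$ takes countably many values. If $Q\ge2$, then $\M_*$ has no atoms, so $\mu=\mu'$. If $Q<2$, then $\M_*=0$. In both cases $V_*-\mu\M_*\in2\pi\Z\cap\sqrt2\pi\Z=\{0\}$.
\end{proof}

\subsection{Conclusion}\label{sec:concl}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\nu_f$ be the law of $h^f$. By (i), $\nu_f\ll\m$. So there is a countable convex combination $\nu$ of the $\nu_f$ such that $\nu_f\ll\nu$ for every $f$. Write $d\nu/d\m=\rho(\ph)q(h)$, where $\rho$ is the density of the law of $\ph$ and $q=0$ when $\rho=0$. By (ii), $K(\ph)=q\,P_\ph$ for $\nu$-almost every $\ph$. Since the similarities include rotations, $q$ is rotation invariant $\m$-almost everywhere.

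Let $b\Subset\D$ be a disc. A composition of similarities is a similarity. So under $\nu$ the law of $h^b$ is absolutely continuous with respect to $\nu$, and its conditional law given $\cF^b$ is $K(\ph^b)=q\,P_{\ph^b}$. Under $\m$ this conditional law is $P_{\ph^b}$. Hence $d\nu/d\m$ equals $q(h^b)$ times an $\cF^b$-measurable function. As $\ph$ is $\cF^b$-measurable, the same is true of $q(h)$. Thus $\mathbf 1_{q>0}\,q^{is}$ is a multiplicative functional for every real $s$.

Theorem \ref{thm:mult} with $s=0$ shows that the event $\{q>0\}$ depends only on $\ph$. Lemma \ref{lem:add} with $V=-\log q$ then shows that $K(\ph)$ is proportional to $e^{-\mu\M}P_\ph$ for $\nu$-almost every $\ph$. If $Q\ge2$, then $\M(h+sg)$ grows exponentially in $s$ for nonzero $g\ge0$. So $\M$ has no positive exponential moment, and $\mu\ge0$. This proves the theorem for discs.

Now let $U\Subset D'\Subset D$, and let $\varrho$ be the density of $h|_{D'}$ in (i). For each disc $B\Subset U$, the function $\varrho\,e^{\mu M_h(U)}$ is measurable with respect to the field outside $B$. It is therefore unchanged by adding any $g\in C_c^\infty(B)$. By a partition of unity, it is unchanged by adding any $g\in C_c^\infty(U)$. So it is measurable with respect to the field outside $U$. This identifies the conditional law of $h|_U$ given the field on $D'\setminus\bar U$. Let $D'\uparrow D$ and use martingale convergence.
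\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:measure}]
By Fubini's theorem, $m_h$ a.s.\ gives no mass to $\partial B(0,r)$, for almost every $r$. By covariance, the same holds for the boundary of any disc $b\Subset\D$. Thus
\[
m_h(\D)=m_{h^b}(\D)+m_h(\D\setminus\bar b).
\]
The last term is $\cF^b$-measurable, as we see by covering $\D\setminus\bar b$ with countably many discs. Lemma \ref{lem:add} gives $m_h(\D)=\mu\M+c(\ph)$.

If $Q\ge2$, then given $\ph$ the variable $\M$ takes arbitrarily small and arbitrarily large values. So in all cases $c\ge0$, and we may take $\mu\ge0$. The signed measure $m_h-\mu M_h$ gives mass $c(\ph^b)\ge0$ to each disc $b$. By the Vitali covering theorem it is a positive measure. Therefore $c(\ph)\ge c(\ph^b)$ for $b=B(0,1/2)$.

By Kakutani's theorem and the description of $T_b$ before \eqref{eq:gap}, the conditional law of $\ph^b$ given $\ph$ is equivalent to the law of $\ph$. Hence $c$ is a.s.\ constant. Taking two disjoint discs gives $c\ge2c$, so $c=0$.
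\end{proof}

\section{Proof of Theorem \ref{thm:RS}}\label{sec:RS}

\emph{Part (a).} Every embedding $f$ extends to an embedding $\tilde f$ of a slightly larger disc. Weight $\nu$ by a positive $\cF_{\tilde f}$-measurable function so that it becomes a probability measure. Then $X^{\tilde f}$ satisfies Assumptions \ref{ass}. By Theorem \ref{thm:main}, the law of $X^f$ is equivalent to $\m$, and $K(\ph)\propto e^{-\mu\M}P_\ph$ for $\m$-almost every $\ph$. In particular $\mu$ does not depend on $f$.

Let $\pi$ be the measure in the statement with $C=1$ and $\mu=0$. In a chart where $\hat g=e^{\sigma}|dz|^2$, we have $R_{\hat g}\,dv_{\hat g}=-\Delta\sigma\,dz$, and the field is read as $X+Q\sigma/2$. By the Cameron--Martin theorem, the curvature term in $\pi$ exactly cancels the zero boundary part of $Q\sigma/2$. So $\pi$ is Markov in discs with kernel $P_\ph$.

It follows that $e^{\mu M_X(\Sigma)}d\nu/d\pi$ is $\cF_f$-measurable for every $f$. By a partition of unity, it is unchanged by adding any smooth function to $X$, including a constant. It is therefore constant almost everywhere.

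\medskip\noindent\emph{Part (b).} On a disc, lift the field to the real-valued distribution whose boundary average lies in $[0,\ell)$. This lift satisfies Assumptions \ref{ass} with $Q=0$. As in (a), $\varrho=d\nu/d\pi_\ell$ is then unchanged by adding smooth functions. So it is a positive function $\varrho(\omega)$ of the instanton alone. We measure periods in units of $\ell$.

Choose smooth analytic simple closed curves $a_j,b_j$ forming a symplectic basis of homology. Choose a round annulus $A$ so thin that each of these curves, with either orientation, is the core of an embedding $f$ of $A$. The measure $\pi_\ell$ is Markov in annuli. Its kernel is given by a zero boundary GFF plus a harmonic extension of the boundary values, the possible lifts being chosen with Gaussian weights. Let $q_A$ be the density of $K_A$ with respect to this kernel. Then $\varrho$ equals $q_A(X\circ f)$ times a function of the field outside $f(\bar A)$.

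Let $\tau$ be a smooth function on $A$, equal to $0$ near the inner boundary and to $\ell$ near the outer boundary. Adding $\tau\circ f^{-1}$ to $X$ on $f(A)$ preserves the measure class and the field outside. It changes $\omega$ by the Poincar\'e dual $c^*$ of the core $c$, with a fixed sign convention. Hence
\[
\log\varrho(\omega+c^*)-\log\varrho(\omega)=\log q_A(X\circ f+\tau)-\log q_A(X\circ f).
\]
Given $\omega$, the measure class of $X\circ f$ depends only on the period $\omega(c)$. So the left side equals $\vartheta(\omega(c))$, for a function $\vartheta:\Z\to\R$ that is the same for all our curves.

Order the pair $a=a_1$, $b=b_1$ so that $a^*(b)=1=-b^*(a)$; in genus zero there is nothing to prove. Adding $a^*$ and $b^*$ in either order gives
\[
\vartheta(l+1)-\vartheta(l)=\vartheta(k-1)-\vartheta(k)\qquad\text{for all }k,l\in\Z.
\]
So the increments of $\vartheta$ are all equal to one number, which equals its own negative. Thus $\vartheta$ is constant. Adding $a^*$ and then the dual $-a^*$ of the reversed curve gives $\vartheta(k)+\vartheta(-k)=0$. Hence $\vartheta=0$. The forms $a_j^*,b_j^*$ generate all instantons, so $\varrho$ is constant. \qed

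\section{Open problems}\label{sec:open}

The main question left open is how far assumption (i) can be weakened. We used it to compare the field with the GFF at small scales, and our argument says nothing about fields that are singular with respect to the GFF.

\begin{problem}
Does Theorem \ref{thm:main} hold if (i) is replaced by the assumption that the field has boundary values on circles, and that the variance of its circle averages grows logarithmically? In particular, does any such interacting field exist for $Q<2$?
\end{problem}

For fields with values in $\R^n$, the two exponents $\gamma$ and $4/\gamma$ are replaced by the sphere $\{\alpha\in\R^n:\ Q\cdot\alpha-|\alpha|^2/2=2\}$. The differential equation of Lemma \ref{lem:ode} becomes an elliptic equation, and the solutions include the Toda fields.

\begin{problem}
Classify the covariant Markov fields that are locally absolutely continuous with respect to the vector-valued GFF.
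\end{problem}

\small
\begin{thebibliography}{99}
\bibitem{AP} J.~Aru and E.~Powell. A characterisation of the continuum Gaussian free field in arbitrary dimensions. \emph{J. \'Ec. polytech. Math.}, 9, 2022.
\bibitem{AW} J.~Aru and G.~Woessner. A martingale-type characterisation of the Gaussian free field and fractional Gaussian free fields. arXiv:2407.16261.
\bibitem{BP} N.~Berestycki and E.~Powell. \emph{Gaussian free field and Liouville quantum gravity}. arXiv:2404.16642.
\bibitem{BPR} N.~Berestycki, E.~Powell and G.~Ray. A characterisation of the Gaussian free field. \emph{Probab. Theory Related Fields}, 176, 2020. arXiv:1802.01195.
\bibitem{BPR2} N.~Berestycki, E.~Powell and G.~Ray. $(1+\eps)$-moments suffice to characterise the GFF. \emph{Electron. J. Probab.}, 26, 2021.
\bibitem{BGS} M.~Bhatia, E.~Gwynne and J.~Sung. Area measures and branched polymers in supercritical Liouville quantum gravity. Preprint, 2024.
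\bibitem{Bog} V.~I.~Bogachev. \emph{Gaussian measures}. American Mathematical Society, 1998.
\bibitem{CKLY} S.~Collier, P.~Kravchuk, Y.-H.~Lin and X.~Yin. Bootstrapping the spectral function: on the uniqueness of Liouville and the universality of BTZ. \emph{J. High Energy Phys.}, 2018.
\bibitem{Dav} F.~David. Conformal field theories coupled to 2-D gravity in the conformal gauge. \emph{Modern Phys. Lett. A}, 3, 1988.
\bibitem{DKRV} F.~David, A.~Kupiainen, R.~Rhodes and V.~Vargas. Liouville quantum gravity on the Riemann sphere. \emph{Comm. Math. Phys.}, 342, 2016.
\bibitem{DK} J.~Distler and H.~Kawai. Conformal field theory and 2D quantum gravity. \emph{Nuclear Phys. B}, 321, 1989.
\bibitem{DRSV1} B.~Duplantier, R.~Rhodes, S.~Sheffield and V.~Vargas. Critical Gaussian multiplicative chaos: convergence of the derivative martingale. \emph{Ann. Probab.}, 42, 2014.
\bibitem{DRSV2} B.~Duplantier, R.~Rhodes, S.~Sheffield and V.~Vargas. Renormalization of critical Gaussian multiplicative chaos and KPZ relation. \emph{Comm. Math. Phys.}, 330, 2014.
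\bibitem{DS} B.~Duplantier and S.~Sheffield. Liouville quantum gravity and KPZ. \emph{Invent. Math.}, 185, 2011.
\bibitem{DL} R.~Durrett and T.~M.~Liggett. Fixed points of the smoothing transformation. \emph{Z. Wahrsch. Verw. Gebiete}, 64, 1983.
\bibitem{GRV} C.~Guillarmou, R.~Rhodes and V.~Vargas. Polyakov's formulation of 2d bosonic string theory. \emph{Publ. Math. IH\'ES}, 130, 2019.
\bibitem{Nel} E.~Nelson. The free Markoff field. \emph{J. Funct. Anal.}, 12, 1973.
\bibitem{Pol} A.~M.~Polyakov. Quantum geometry of bosonic strings. \emph{Phys. Lett. B}, 103, 1981.
\bibitem{Pow} E.~Powell. Critical Gaussian multiplicative chaos: a review. \emph{Markov Process. Related Fields}, 27, 2021.
\bibitem{Sch} O.~Schramm. Scaling limits of loop-erased random walks and uniform spanning trees. \emph{Israel J. Math.}, 118, 2000.
\bibitem{Sha} A.~Shamov. On Gaussian multiplicative chaos. \emph{J. Funct. Anal.}, 270, 2016.
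\end{thebibliography}

\end{document}
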